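\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\def\Pr{\mathbb{P}}
\def\e{\epsilon}
\def\la{\lambda}
\def\val{\mathrm{val}}

\title{Locality of the length of the longest cycle in sparse graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that if $G_n$ converges locally to a random tree $T$, and its giant component withstands the deletion of $o(n)$ vertices, then its longest cycle has length $(\ell(T)+o(1))n$. Here $\ell(T)$ is the largest density of an invariant family of disjoint bi-infinite paths in $T$. The graphs need be neither random nor regular. This gives scaling limits, throughout the supercritical phase, for percolation on constant-degree expanders of large girth, for random graphs with given degrees and for inhomogeneous random graphs. The main step is a deterministic substitute for sprinkling. It needs only a polylogarithmic isoperimetric inequality, and it also applies to percolation on $\mathbb{Z}^d$. Locality can fail, even for expanders, when the limit contains cycles.
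\end{abstract}

\section{Introduction}
Write $L(G)$ for the length of a longest cycle of a graph $G$, with $L(G)=0$ if $G$ is a forest. Ajtai, Koml\'os and Szemer\'edi \cite{AKS} confirmed a conjecture of Erd\H{o}s by showing that for every $c>1$ the binomial random graph $G(n,c/n)$ has a cycle of linear length w.h.p.\footnote{That is, with probability tending to $1$ as $n\to\infty$. Logarithms are natural, and $N(A)$ is the set of vertices outside $A$ with a neighbour in $A$.} Linear lower bounds are now known for many sparse graphs. It is much harder to decide whether $L/n$ converges, and which features of the graph determine the limit. Earlier work has followed three approaches.

The first applies when the average degree is large. One removes a few local obstructions and proves that the remainder is Hamiltonian, as in the work of Frieze \cite{F86}. In this way Anastos and Frieze \cite{AF} showed that $L(G(n,c/n))/n$ converges for large $c$. Anastos \cite{A23} extended this to $c\geq20$, and a central limit theorem in the same range appears in \cite{AEKP}.

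The second approach works near the phase transition and studies the kernel. It was introduced by \L{}uczak \cite{Luczak}. For $c=1+\e$ with $\e$ small, it gives the upper bound $1.7395\e^2n$ of Kemkes and Wormald \cite{KW} and the lower bound $1.581\e^2n$ of Anastos \cite{A22}. The latter paper observes that sprinkling ties $L(G(n,c/n))$ to the problem of covering vertices by long disjoint paths. This observation is our starting point. The non-rigorous cavity computation of Marinari and Semerjian \cite{MS} makes a similar substitution, replacing a cycle by a $2$-regular subgraph.

The third approach uses expansion. Call a sequence of graphs of bounded degree \emph{expanders} if, for some $h>0$, every set $A$ of at most half the vertices has $|N(A)|\geq h|A|$. Expanders contain cycles of linear length \cite{K19}, and long cycles survive percolation under suitable conditions \cite{CDEK}. For percolation on regular expanders of large girth, Krivelevich, Lubetzky and Sudakov \cite{KLS} found the asymptotic sizes of the giant component and of its $2$-core, but only the order of the longest path. Sharp results are available under stronger hypotheses, which force a spanning or almost spanning cycle. Examples are large expansion \cite{DMMPS}, polylogarithmic toughness \cite{CHS}, and vertex-transitivity with large degree \cite{MZ}. They do not cover irregular graphs in which every cycle misses a substantial proportion of the vertices.

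We show that for locally tree-like graphs the answer is determined by the local limit. Let $G_n$ be a graph on $n$ vertices, random or not, and let $(T,o)$ be a random rooted locally finite connected graph. We say that $G_n$ \emph{converges locally} to $(T,o)$ if, for every $R$ and every rooted graph $B$, the proportion of vertices of $G_n$ whose $R$-ball is isomorphic to $B$ tends in probability to the probability that the $R$-ball of $o$ is isomorphic to $B$. Such a limit is unimodular; see \cite{AL} for this notion.

Put $\theta=\Pr(T\text{ is infinite})$. We say that $G_n$ has a \emph{stable giant} if for every $\e>0$ there is $\delta>0$ such that, w.h.p., every set $X$ of at most $\delta n$ vertices leaves a component of $G_n-X$ with at least $(\theta-\e)n$ vertices. For example, expanders have a stable giant, with $\theta=1$. When $T$ is a tree, define
\[
\ell(T)=\sup\Pr(d_H(o)=2).
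\]
The supremum is over random subgraphs $H$ of $T$, with all degrees $0$ or $2$, such that $(T,H,o)$ is unimodular. Finally, let $\Phi(G)$ be the largest number of vertices in a $2$-regular subgraph of $G$. Computing $\Phi$ is a weighted matching problem, so it takes polynomial time.

\begin{theorem}\label{thm:main}
Suppose that $G_n$ converges locally to a random tree $(T,o)$ and has a stable giant. Then $L(G_n)/n$ and $\Phi(G_n)/n$ both converge in probability to $\ell(T)$.
\end{theorem}

Some global hypothesis is needed, as two copies of a graph joined by one edge show. Under a natural ergodicity assumption, stability is exactly the condition for the conclusion to survive the deletion of $o(n)$ vertices (Proposition \ref{prop:converse}).

\begin{corollary}\label{cor:models}
In each of the following cases $L(G_n)/n$ converges in probability to $\ell(T)$, where $T$ is the local limit.
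\begin{itemize}
\item[(a)] $G_n$ keeps each edge of $H_n$ independently with probability $p\in(0,1]$, where the $H_n$ are $d$-regular expanders whose girth tends to infinity. The limit depends only on $d$ and $p$.
\item[(b)] $G_n$ is uniform among the graphs with a given degree sequence. The empirical degree distribution converges, together with its mean, to a law $\mathcal D$ with finite mean and $\Pr(\mathcal D\geq3)>0$.
\item[(c)] $G_n$ is an inhomogeneous random graph with an irreducible graphical kernel, in the sense of \cite{BJR}. This includes $G(n,c/n)$ for every $c>0$.
\end{itemize}
\end{corollary}

Theorem \ref{thm:main} rests on a deterministic statement which assumes nothing about degrees or girth. Given $U\subseteq V(G)$, let $\sigma(i,s)$ be the least size of a set $X$ such that $G-X$ has at least $i$ components, each containing at least $s$ vertices of $U$. If there is no such $X$, put $\sigma(i,s)=\infty$. For $s_0\geq2$, call $(G,U)$ \emph{$s_0$-cohesive} if
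\[
\sigma(i,s)\geq i\log^3 s\qquad\text{for all }i\geq2\text{ and }s\geq s_0 .
\]

\begin{theorem}\label{thm:merge}
There is an absolute constant $C$ such that the following hold.
\begin{itemize}
\item[(a)] Let $(G,U)$ be $s_0$-cohesive. If $m$ disjoint paths cover $N$ vertices of $U$ and $N/m\geq Cs_0^2$, then
\[
L(G)\geq\Big(1-\frac{C}{\log(N/m)}\Big)N .
\]
\item[(b)] Let $0<h\leq1$, and suppose that $|N(A)|\geq h|A|$ for every set $A$ of at most half the vertices of $G$. If $m$ disjoint paths cover $N$ vertices, then
\[
L(G)\geq N-C\sqrt{Nm\log(3N/m)/h}.
\]
\end{itemize}
\end{theorem}

Cohesion is far weaker than expansion, and it holds in finite-dimensional models.

\begin{theorem}\label{thm:lattice}
Let $d\geq2$ and $p>p_c(\mathbb Z^d)$. Let $G$ be the graph of open edges of bond percolation with parameter $p$ on $\{1,\dots,r\}^d$. Then $L(G)/r^d$ converges in probability to a constant as $r\to\infty$.
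\end{theorem}

On the other hand, the assumption in Theorem \ref{thm:main} that the limit is a tree cannot be dropped.

\begin{theorem}\label{thm:nonlocal}
There is a locally convergent sequence of expanders of maximum degree $4$ along which $L(G)/|V(G)|$ has upper limit $1$ and lower limit at most $1-10^{-4}$.
\end{theorem}

\subsection{The sprinkling argument}
We recall how paths are joined in $G(n,p)$; see \cite{AKS,A22}. Set aside a small proportion of the edges, and in the remaining graph find many disjoint paths of a large length $K$. Draw an arc from one path to another if a reserved edge joins the last $\e K$ vertices of the first to the first $\e K$ vertices of the second. For large $K$ this random digraph has an almost spanning cycle, which gives a cycle of $G(n,p)$ through most vertices of the paths.

The argument needs reserved edges between arbitrary pairs of vertices. In a host graph of constant degree, reserved edges join only neighbours, while the ends of the paths may be far apart. In a deterministic graph there is nothing to reserve.

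\subsection{Sketch of the proof of Theorem \ref{thm:main}}
We first relax the problem by allowing any subgraph of maximum degree $2$ and charging a penalty for each end of a path. The relaxed optimum is a local quantity. When short cycles are rare, it is attained by a subgraph consisting mostly of long paths and long cycles. It remains to join these.

To do so we move the end of a path by P\'osa rotations \cite{Posa}, and we also let it retract along its path at a cost of one per vertex lost. Let $S_\tau$ be the set of vertices that the end can reach at cost at most $\tau$. Two facts drive the proof. First, $S_\tau$ has at most twice as many neighbours as it has intervals on the original paths. Second, an interval that first appeared at cost $b$ has more than $\tau-b$ vertices, because the end can keep retracting along it. So for some $\tau$ there are few intervals, and $N(S_\tau)$ is a small separator. If no small separator exists, the end reaches the end of another path cheaply.

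\subsection{Organization of the paper}
Section \ref{sec:prelim} treats the relaxed problem and shows that a stable giant is cohesive. Section \ref{sec:procedure} describes and analyses the rotation procedure and proves Theorem \ref{thm:merge}. The remaining theorems are proved in Section \ref{sec:proofs}. The appendices contain the proofs of two lemmas and of Corollary \ref{cor:models}.

\section{The 2-matchings and the giant of a sparse graph}\label{sec:prelim}
A \emph{2-matching} is a set of edges forming a subgraph of maximum degree at most $2$. For $\la\geq1$ put $g(0)=0$, $g(1)=-\la$ and $g(2)=1$, and define
\[
\val(H)=\sum_{v\in V(G)}g(d_H(v)),\qquad \mu_\la(G)=\max\{\val(H):H\text{ is a 2-matching of }G\}.
\]
Clearly $L(G)\leq\Phi(G)\leq\mu_\la(G)$. The next lemma is proved in Appendix \ref{app:local}.

\begin{lemma}\label{lem:local}
If $G_n$ converges locally, then $\mu_\la(G_n)/n$ converges in probability to a constant $m_\la$. This constant depends only on $\la$ and the law of the limit.
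\end{lemma}

We pass from stability to cohesion by the standard device of removing a largest non-expanding set.

\begin{lemma}\label{lem:cohesive}
Suppose that $G_n$ converges locally and has a stable giant. For every $\e>0$ there are $k$ and $s_0$ such that w.h.p.\ some set $U$ has the following two properties: $(G_n,U)$ is $s_0$-cohesive, and at most $\e n$ vertices outside $U$ lie in components with at least $k$ vertices.
\end{lemma}
\begin{proof}
Let $\eta=\e/22$ and choose $k$ with $\Pr(|V(T)|\geq k)\leq\theta+\eta$. Let $Y$ be the set of vertices in components with at least $k$ vertices. W.h.p.\ $|Y|\leq(\theta+2\eta)n$. If $\theta\leq20\eta$, take $U=\emptyset$.

Otherwise let $\delta$ be given by stability for $\eta$. Let $W\subseteq Y$ be a largest set with $|W|\leq2|Y|/3$ and $|N(W)|\leq\delta|W|$. The graph $G_n-N(W)$ has a component with at least $(\theta-\eta)n>2|Y|/3$ vertices. This component lies in $Y$, and it is too large to lie in $W$, so it avoids $W$. Hence $|W\cup N(W)|\leq3\eta n\leq|Y|/6$. Put $U=Y\setminus(W\cup N(W))$.

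Suppose that $G_n-X$ has $i\geq2$ components, each with at least $s$ vertices of $U$. Take the $\lfloor i/2\rfloor$ of them with the fewest vertices of $U$, and let $A$ be the set of their vertices in $U$. Then $is/3\leq|A|\leq|Y|/2$, so $|W\cup A|\leq2|Y|/3$. Moreover $N(W\cup A)\subseteq N(W)\cup X$. The maximality of $W$ gives $|X|>\delta|A|\geq\delta is/3$, which exceeds $i\log^3s$ for large $s$.
\end{proof}

\section{The rotation procedure}\label{sec:procedure}
Throughout this section $G$ and $U\subseteq V(G)$ are fixed. The \emph{weight} $w(H)$ of a subgraph or vertex set $H$ is its number of vertices in $U$. A \emph{linear forest} is a union of disjoint paths, where single vertices count as paths. We orient each path from its \emph{tail} to its \emph{head}. A \emph{zone} of a path is a subpath containing the head.

\begin{lemma}\label{lem:rotation}
Let $F$ be a linear forest with $m\geq2$ paths, each with a zone of weight $D\geq1$. Divide the paths into two non-empty classes, the sources and the targets. Let $A$ and $B$ be the vertex sets of the source zones and of the target zones. Suppose that every set $X\subseteq V(G)\setminus(A\cup B)$ separating $A$ from $B$ has at least $\kappa$ vertices. Let $t\geq D$ be an integer such that
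\begin{equation}\label{eq:budget}
(t-D+1)\kappa>2w(F)\log(3t+3).
\end{equation}
Then $G$ contains a linear forest $F'$ with $m-1$ paths and $w(F')\geq w(F)-t-D$.

If in addition $m=2$, the target equals its zone and the source has weight at least $t+2$, then $F'$ can be taken to be a path joining the two tails.
\end{lemma}

We allow $\kappa=\infty$ when no such set $X$ exists.

\subsection{The description of the procedure}
A \emph{state} is a linear forest with $m$ paths, one starting at each tail of $F$. One of these paths is \emph{active}, and its last vertex $v$ is the \emph{active vertex}. We write $u^-$ and $u^+$ for the predecessor and successor of a vertex $u$ in the current state. An \emph{initial state} is $F$ with one of the sources active. There are four moves, and in the last three $u$ is a neighbour of $v$ in $G$.
\begin{itemize}
\item \emph{Retraction.} If $v$ is not a tail, delete $v$. The vertex $v^-$ becomes active.
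\item \emph{Extension.} If $u$ is not in the state, append $u$ to the active path. The vertex $u$ becomes active.
\item \emph{Rotation.} If $u\neq v^-$ lies on the active path, add $uv$ and delete $uu^+$. The vertex $u^+$ becomes active.
\item \emph{Transfer.} If $u$ lies on an inactive path, is not its tail and is not in $B$, add $uv$ and delete $u^-u$. The path ending at $u^-$ becomes active.
\end{itemize}
A \emph{run} is a sequence of moves from an initial state. Its \emph{cost} is the number of retractions that delete a vertex of $U$. So the state it produces has weight at least $w(F)$ minus the cost. A vertex is \emph{touched} by a run if it is active at some point of the run, including the beginning and the end.

Every move preserves the following two properties.
\begin{itemize}
\item[(I1)] Each inactive path ends at a head of $F$, and each target zone is a final segment of an inactive path.
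\item[(I2)] An untouched vertex lies in the state if and only if it lies in $F$, and it then has the same degree in both. Every edge of $F$ missing from the state has a touched end.
\end{itemize}
For (I1), only a transfer alters an inactive path, and it does so at a vertex preceding any target zone on that path. For (I2), a move changes the degrees only of the old and the new active vertex, and any edge it deletes contains the new one. An immediate consequence of (I2) is:
\begin{itemize}
\item[(I3)] If a vertex $x$ of $F$ and all its neighbours in $F$ are untouched, then the edges of the state at $x$ are exactly its edges in $F$.
\end{itemize}

Call a state \emph{terminal} if one of the following holds. In each case the stated operation gives a linear forest with $m-1$ paths, at a further loss of weight at most $D$.
\begin{itemize}
\item[(T1)] The active vertex $v$ has a neighbour $u\in B$. Delete the part of the zone after $u$ and add $uv$.
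\item[(T2)] The vertex $v$ is adjacent to the tail of an inactive path. Add that edge.
\item[(T3)] The active path is a single vertex. Delete it.
\end{itemize}

\subsection{Proof of Lemma \ref{lem:rotation}}
It is enough to find a run of cost at most $t$ that ends in a terminal state. This also gives the last assertion of the lemma. Indeed, in that setting no transfer is possible, so (T3) would require cost at least $t+1$. Also (T2) is then a case of (T1), which produces a path joining the two tails.

Suppose that there is no such run. For an integer $0\leq\tau\leq t$, let $S_\tau$ be the set of vertices touched by some run of cost at most $\tau$. If $D\leq\tau\leq t$, then retracting along the source zones shows that $A\subseteq S_\tau$. By (I1) and (T1), $B$ is disjoint from $S_\tau\cup N(S_\tau)$. Therefore
\begin{equation}\label{eq:cut}
|N(S_\tau)|\geq\kappa\qquad\text{for }D\leq\tau\leq t.
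\end{equation}
The \emph{intervals at level $\tau$} are the components of the subgraph of $F$ induced by $S_\tau\cap V(F)$. Let $c_\tau$ be their number.

\begin{claim}\label{claim:boundary}
For $\tau\leq t$ we have $|N(S_\tau)|\leq2c_\tau$.
\end{claim}
\begin{proof}
Let $u\in N(S_\tau)$. Take a run of cost at most $\tau$ whose final active vertex $v$ is adjacent to $u$. The vertex $u$ is untouched. It lies in the state, since otherwise an extension would put it in $S_\tau$. By (I2) it lies in $F$.

Suppose that no neighbour of $u$ in $F$ belongs to $S_\tau$. By (I3), the edges of the state at $u$ are its edges in $F$, so $u\neq v^-$. The state is not terminal, so $u$ is neither in $B$ nor the tail of an inactive path. Hence a rotation or a transfer at $u$ is available. It costs nothing and makes a neighbour of $u$ in $F$ active, a contradiction.

So every vertex of $N(S_\tau)$ is adjacent in $F$ to an interval. Each interval has at most two such neighbours.
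\end{proof}

For an interval $I$ at level $\tau$, let $b(I)$ be the least $b$ such that $I$ meets $S_b$.

\begin{claim}\label{claim:age}
Every interval $I$ at level $\tau\leq t$ satisfies $w(I)\geq\tau-b(I)+1$.
\end{claim}
\begin{proof}
Take a run of cost at most $b(I)$ that touches $I$, and stop it when it first does so, at a vertex $x$. No other vertex of $I$ is touched. The neighbours of $I$ in $F$ are untouched too, as they lie outside $S_\tau$.

We show that the active path, read backwards from $x$, follows $F$ until it either ends or leaves $I$. This is clear if no move has been made. Otherwise, by (I3), just before the last move every vertex of $I$ had exactly its edges in $F$. So the last move was not an extension. It deleted an edge $xy$ of $F$ and added no edge at $x$, and $y$ is the only other vertex of $I$ whose edges can have changed. The remaining edge at $x$, if there is one, leads along $F$ away from $y$. The assertion follows.

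Now retract repeatedly. At total cost at most $b(I)+w(I)$, either the active path becomes a single vertex, or a neighbour of $I$ in $F$ becomes active. The first outcome is terminal, and the second touches a vertex outside $S_\tau$. Both are impossible if $b(I)+w(I)\leq\tau$.
\end{proof}

For $x\in U\cap V(F)\cap S_\tau$, put $a_\tau(x)=\tau-b(I)+1$, where $I$ is the interval at level $\tau$ containing $x$. By Claim \ref{claim:age}, the numbers $1/a_\tau(x)$ sum to at least $1$ over each interval. As $\tau$ increases, the interval containing $x$ grows, so its value of $b$ does not increase. Hence $a_\tau(x)$ is strictly increasing in $\tau$, and it takes values in $\{1,\dots,t+1\}$. It follows that
\[
\sum_{\tau=0}^tc_\tau\leq\sum_{x\in U\cap V(F)}\ \sum_{\tau\leq t:\,x\in S_\tau}\frac1{a_\tau(x)}\leq w(F)\sum_{a=1}^{t+1}\frac1a\leq w(F)\log(3t+3).
\]
With \eqref{eq:cut} and Claim \ref{claim:boundary}, this contradicts \eqref{eq:budget}. \qed

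\subsection{Proof of Theorem \ref{thm:merge}}
The next lemma chooses the sources and targets. Its proof is in Appendix \ref{app:split}.

\begin{lemma}\label{lem:split}
Let $Z_1,\dots,Z_i$, where $i\geq2$, be disjoint connected vertex sets with union $Z$. Suppose that every $X\subseteq V(G)\setminus Z$ which leaves them in distinct components of $G-X$ has at least $\sigma>0$ vertices. Then they can be divided into two non-empty classes, with unions $A$ and $B$, so that every $X\subseteq V(G)\setminus Z$ separating $A$ from $B$ has at least $\sigma/4$ vertices.
\end{lemma}

\begin{proposition}\label{prop:sum}
Suppose that $G$ contains a linear forest with $m$ paths and weight $N\geq1$. For $i\geq2$ let
\[
\Lambda_i=\min_{D\geq1}\Big\{2D+\frac{8N\log(3+3N/i)}{\sigma(i,D)}\Big\},
\]
the minimum being over integers. Then $L(G)\geq N-3-\Lambda_2-\sum_{i=2}^m\Lambda_i$.
\end{proposition}
\begin{proof}
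We may assume that the right-hand side is positive. Consider a linear forest with $i\geq2$ paths and weight at most $N$. We show that one path can be eliminated at a loss of at most $\Lambda_i$.

If some path has weight at most $\Lambda_i$, delete it. Otherwise $\Lambda_i<N/i$. Let $D$ attain $\Lambda_i$, and give each path a zone of weight $D$. Lemma \ref{lem:split} provides sources and targets with $\kappa=\sigma(i,D)/4$. Put
\[
t=D+\Big\lfloor\frac{8N\log(3+3N/i)}{\sigma(i,D)}\Big\rfloor .
\]
Then $t+D\leq\Lambda_i<N/i$, so \eqref{eq:budget} holds. Lemma \ref{lem:rotation} eliminates a path at a loss of at most $\Lambda_i$.

We repeat this step, deleting end vertices whenever the weight exceeds $N$. The result is a single path $P$ with $N\geq w(P)\geq N-\sum_{i=2}^m\Lambda_i\geq\Lambda_2+3$.

To close $P$, let $D$ attain $\Lambda_2$. Delete an edge $xy$ of $P$ so that one of the two resulting paths has weight $D$. Make this path the target and its own zone, and take $x$ and $y$ as the tails. The other path is the source, with a zone of weight $D$. We may take $\kappa=\sigma(2,D)$ and
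\[
t=D+\lfloor2N\log(3+3N)/\sigma(2,D)\rfloor .
\]
Then $t+D\leq\Lambda_2\leq w(P)-3$. So \eqref{eq:budget} holds, and the source has weight at least $t+2$. Lemma \ref{lem:rotation} gives a path from $x$ to $y$ of weight at least $w(P)-\Lambda_2\geq3$. The edge $xy$ closes it into a cycle.
\end{proof}

Write $K_i=N/i$ for $2\leq i\leq\max\{m,2\}$. For part (a) of Theorem \ref{thm:merge}, take $D=\lceil K_i/\log^2K_i\rceil$. If $C$ is large, then $D\geq\sqrt{K_i}\geq s_0$. Cohesion gives $\Lambda_i=O(K_i/\log^2K_i)$, and comparison with an integral gives
\[
\sum_i\frac{N/i}{\log^2(N/i)}=O\Big(\frac N{\log(N/m)}\Big).
\]

For part (b), take $U=V(G)$. Applying expansion to the union of the $\lfloor i/2\rfloor$ smallest of the $i$ components shows that $\sigma(i,D)\geq hiD/3$. With $D=\lceil\sqrt{K_i\log(3+3K_i)/h}\rceil$ we get $\Lambda_i=O(D)$. These terms sum to $O(\sqrt{Nm\log(3N/m)/h})$. \qed

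\section{Proof of Theorems \ref{thm:main}, \ref{thm:lattice} and \ref{thm:nonlocal}}\label{sec:proofs}
Let $\pi_K(G)$ be the largest number of vertices covered by disjoint paths, each with at least $K$ vertices. We use Theorem \ref{thm:merge} through the following lemma.

\begin{lemma}\label{lem:pi}
Given $\e$, $k$ and $s_0$, the following holds for all large $K$. Let $G$ have $n$ vertices and let $(G,U)$ be $s_0$-cohesive. If at most $\e n$ vertices outside $U$ lie in components with at least $k$ vertices, then $L(G)\geq\pi_K(G)-2\e n$.
\end{lemma}
\begin{proof}
Assume that $K\geq k$ and $\pi_K(G)>2\e n$. An optimal family has $m\leq n/K$ paths and covers $N\geq\pi_K(G)-\e n\geq\e n$ vertices of $U$. So $N/m\geq\e K$. For large $K$, Theorem \ref{thm:merge}(a) gives $L(G)\geq N-\e n$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Fix $\e>0$. By Lemmas \ref{lem:cohesive} and \ref{lem:pi}, there is $K$ such that w.h.p.\ $L(G_n)\geq\pi_K(G_n)-2\e n$. Let $\la\geq\max\{K/\e,1\}$ and let $H$ attain $\mu_\la(G_n)$.

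At least $\mu_\la(G_n)$ vertices have degree $2$ in $H$. Since $\val(H)\geq0$, at most $n/\la$ have degree $1$. So the non-trivial paths of $H$ with fewer than $K$ vertices cover at most $\e n$ vertices. Since $T$ is a tree, w.h.p.\ at most $\e n$ vertices of $G_n$ lie on cycles of length less than $K$. Hence $\pi_K(G_n)\geq\mu_\la(G_n)-2\e n$, and w.h.p.
\[
\mu_\la(G_n)-4\e n\leq L(G_n)\leq\Phi(G_n)\leq\mu_\la(G_n).
\]
The constants $m_\la$ of Lemma \ref{lem:local} are non-increasing in $\la$. So $L(G_n)/n$ and $\Phi(G_n)/n$ converge in probability to $m_\infty=\lim_{\la\to\infty}m_\la$.

It remains to show that $m_\infty=\ell(T)$. Mark the edges of a longest cycle of $G_n$ and choose a uniform root. The laws of these marked rooted graphs are tight. Any subsequential limit is a unimodular triple $(T,H,o)$ in which $H$ has degrees $0$ and $2$ and $\Pr(d_H(o)=2)=m_\infty$. Thus $m_\infty\leq\ell(T)$.

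Conversely, let $(T,H,o)$ be any triple as in the definition of $\ell(T)$. Every unimodular marked tree is the local limit of finite marked graphs \cite{EL2,BLS}. Let $(G'_j,H'_j)$ be such a sequence. Delete from $H'_j$ the edges at vertices where it has degree greater than $2$. By local convergence this affects a vanishing proportion of the vertices, so
\[
\mu_\la(G'_j)\geq\big(\Pr(d_H(o)=2)-o(1)\big)|V(G'_j)|.
\]
The graphs $G'_j$ have the same local limit as $G_n$. Lemma \ref{lem:local} therefore gives $m_\la\geq\Pr(d_H(o)=2)$ for every $\la$, and so $m_\infty\geq\ell(T)$. \qed

\medskip
The same limit holds for the longest path, whose number of vertices lies between $L$ and $\max\{\pi_K,K\}$. We also have a converse.

\begin{proposition}\label{prop:converse}
Let $G_n$ be deterministic and converge locally to a tree $T$ with $\ell(T)>0$. Suppose that the law $\nu$ of $T$ conditioned to be infinite is extremal among unimodular laws. Then $G_n$ has a stable giant if and only if $L(G_n-X_n)=(\ell(T)+o(1))n$ for every sequence of vertex sets $X_n$ of size $o(n)$.
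\end{proposition}
\begin{proof}
Deleting $o(n)$ vertices preserves both the local limit and stability. So one direction follows from Theorem \ref{thm:main}.

If stability fails, then along a subsequence there are sets $X_n$ of size $o(n)$ such that all components of $G_n-X_n$ have at most $(\theta-\e)n$ vertices. Suppose that $L(G_n-X_n)=(\ell(T)+o(1))n$, and let $C_n$ be a component containing a longest cycle. Passing to a further subsequence, $|C_n|/n\to a\in(0,\theta-\e]$ and $C_n$ converges locally to a unimodular law $\nu'$ on infinite trees. We have $a\nu'\leq\theta\nu$, so $\nu'=\nu$ by extremality. Finite trees have no $2$-regular subgraphs, so $\ell(\nu)=\ell(T)/\theta$. Marking a longest cycle as above gives $L(C_n)\leq(a\ell(T)/\theta+o(1))n$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lattice}}
Put $n=r^d$ and regard $G$ as part of percolation on $\mathbb Z^d$. Let $\theta$ be the probability that the origin lies in the infinite cluster, and let $\mathcal C$ be the largest component of $G$. W.h.p.\ $|\mathcal C|=(\theta+o(1))n$; see \cite{PP}. We use two results of Pete \cite{Pete}, which hold for some $\alpha=\alpha(d,p)>0$.
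\begin{itemize}
\item[(P1)] Call a vertex \emph{$M$-bad} if it lies in a finite connected subset $S$ of the infinite cluster such that $|S|\geq M$ and fewer than $\alpha|S|^{1-1/d}$ open edges leave $S$. The probability that the origin is $M$-bad tends to $0$ as $M\to\infty$.
\item[(P2)] W.h.p., every connected $S\subseteq\mathcal C$ with $\log^3r\leq|S|\leq|\mathcal C|/2$ is left by at least $\alpha|S|^{1-1/d}$ edges of $G$.
\end{itemize}
Fix $\e>0$. Let $U$ consist of the vertices of $\mathcal C$ which lie in the infinite cluster, are not $M$-bad, and are at distance more than $\log^3r$ from the boundary of the box. For large $k$ and $M$, the ergodic theorem shows that w.h.p.\ at most $\e n$ vertices outside $U$ lie in components of $G$ with at least $k$ vertices.

Suppose that $G-X$ has $i\geq2$ components, each with at least $s\geq M$ vertices of $U$. All but at most one of them have at most $|\mathcal C|/2$ vertices. Each of those sends at least $\alpha\sqrt s$ edges to $X$. This follows from (P2) if the component has at least $\log^3r$ vertices. Otherwise it avoids the boundary of the box, and we use the definition of $U$. Thus $2d|X|\geq(i-1)\alpha\sqrt s$, and $(G,U)$ is $s_0$-cohesive for a constant $s_0$. By Lemma \ref{lem:pi}, for every large $K$, w.h.p.
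\[
\pi_K(G)-2\e n\leq L(G)\leq\pi_K(G)+K .
\]

Deleting an edge changes $\pi_K$ by at most $2K$. Cut the box into boxes of side $R$, discarding the incomplete ones. This changes $\pi_K$ by $O(Kn/R)+o(n)$ and turns it into a sum of independent, identically distributed terms. Letting $r\to\infty$ and then $R\to\infty$, we see that $\pi_K(G)/n$ converges in probability to a constant. These constants are non-increasing in $K$, and $L(G)/n$ converges to their limit. \qed

\subsection{Proof of Theorem \ref{thm:nonlocal}}
Lubotzky, Phillips and Sarnak \cite{LPS} constructed connected non-bipartite $6$-regular Cayley graphs whose girth tends to infinity and whose non-trivial eigenvalues have absolute value at most $2\sqrt5$. Let $s_1^{\pm1},s_2^{\pm1},s_3^{\pm1}$ be the generators. Let $H$ be either one of these graphs or its bipartite double cover, with the inherited edge labels. Both families are expanders.

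We build a graph $G(H)$ using the exclusive-or gadget of Garey, Johnson and Tarjan \cite{GJT}. For each $x\in V(H)$ take a vertex $p_x$. Join $p_x$ to $p_{xs_1}$ by an edge, and also by a path $P_x$ with $24$ interior vertices. Divide these vertices into six consecutive groups of four, indexed by the generators in a fixed order. For each edge $xy$ of $H$, with $y=xs$, let $a_1,\dots,a_4$ be group $s$ of $P_x$ and let $b_1,\dots,b_4$ be group $s^{-1}$ of $P_y$. Join each $a_j$ to $b_j$ by a path of length two, called a \emph{rung}. The two groups and the four rungs form the \emph{gadget} of $xy$.

The graph $G(H)$ has $37|V(H)|$ vertices and maximum degree $4$. It can be partitioned into connected sets of bounded size, one for each vertex of $H$, so that adjacent vertices of $H$ give adjacent sets. Hence these graphs are expanders. In both families, every labelled ball of fixed radius in $H$ is eventually a ball of the free group. So the two families of graphs $G(H)$ have the same local limit, and we interleave them.

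Call a group $a_1,\dots,a_4$ on $P_x$ \emph{open} in a subgraph if, among the five edges of $P_x$ that meet the group, the subgraph uses exactly the first, third and fifth. Call it \emph{closed} if the subgraph uses exactly the second and fourth.

Suppose that $H$ is bipartite. Take all the rungs. For $x$ in one colour class, make all groups of $P_x$ open. For $x$ in the other class, make them closed and take the edge $p_xp_{xs_1}$. The result is a $2$-factor whose cycles follow the orbits of $s_1$. Their lengths tend to infinity, so Theorem \ref{thm:merge}(b) gives $L(G(H))=(1-o(1))|V(G(H))|$.

Suppose now that $H$ is not bipartite, and consider a cycle of length greater than $6$ that misses $j$ vertices. All but at most $j$ gadgets are fully covered. In a fully covered gadget the cycle uses all four rungs, so each of the two groups is open or closed. Exactly one is open, as otherwise the cycle would contain a $6$-cycle. Consecutive groups of $P_x$ share an edge. So if all six gadgets at $x$ are fully covered, the groups of $P_x$ are all open or all closed, and we colour $x$ accordingly. Colour the remaining vertices, at most $2j$ in number, arbitrarily.

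This colouring of $H$ has at most $12j$ monochromatic edges. By the eigenvalue bound, every $2$-colouring leaves at least a fraction $(1-2\sqrt5/6)/2>1/8$ of the $3|V(H)|$ edges monochromatic. Hence $j\geq|V(H)|/32>10^{-4}|V(G(H))|$. \qed

\section{Concluding Remarks}
Theorem \ref{thm:main} identifies the limit through a variational problem on the tree. We have not solved that problem in closed form for the models of Corollary \ref{cor:models}. In particular, we give no new numerical bound for $G(n,(1+\e)/n)$. The proof of Lemma \ref{lem:local} does express the limit, to any accuracy, as the expectation of a function of a bounded neighbourhood of the root.

We have not optimised the exponent $3$ in the definition of cohesion. The argument loses one logarithm in the harmonic sum of Lemma \ref{lem:rotation}, and it also pays separately at every scale of path length. This suggests the following question.

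\begin{question}
Does the conclusion of Lemma \ref{lem:pi} hold if $\log^3s$ is replaced, in the definition of cohesion, by an arbitrary function tending to infinity?
\end{question}

It is also natural to ask for analogues for directed cycles, where rotations are unavailable, and for loose cycles in hypergraphs, where the relaxation is no longer a matching problem.

\appendix
\section{Proof of Lemma \ref{lem:local}}\label{app:local}
We adapt the local improvement method that Nguyen and Onak \cite{NO} and Elek and Lippner \cite{EL1} used for matchings. First let $G$ have $n$ vertices and maximum degree at most $\Delta$, and fix a large integer $r$. A \emph{switch} for a 2-matching $H$ is a set $S$ of edges, contained in some ball of radius $r$, such that $H\triangle S$ is a 2-matching. Its \emph{gain} is $\val(H\triangle S)-\val(H)$.

\begin{claim}\label{claim:switch}
The positive gains of the switches for $H$ sum to at least $\mu_\la(G)-\val(H)-C\la n/r$, where $C$ is an absolute constant.
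\end{claim}
\begin{proof}
Let $H^*$ be optimal. At each vertex $v$, pair edges of $H\setminus H^*$ with edges of $H^*\setminus H$ for as long as possible. There remain $|d_H(v)-d_{H^*}(v)|\leq2$ \emph{surplus} edges. If there are two, pair them with each other. These pairs decompose $H\triangle H^*$ into open and closed trails. Flipping one trail changes the degree of $v$ from $d_H(v)$ to $d_{H^*}(v)$ if the trail contains the surplus edges at $v$, and otherwise leaves it unchanged. So each flip gives a 2-matching, and the gains of the trails sum to $\mu_\la(G)-\val(H)$.

Trails with at most $r$ edges are switches. Cut the other trails into pieces with between $r/2$ and $r$ edges. There are at most $4n/r$ pieces. Flipping a piece has the effect just described, except at its two ends. After the flip, deleting at most two edges at these ends restores a 2-matching. So each piece gives a switch, and for large $r$ all the switches obtained are distinct. The gains of the switches coming from one trail sum to the gain of that trail, up to an error $O(\la)$ for each piece.
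\end{proof}

Start from $H_0=\emptyset$. In each round, give independent uniform labels to the switches of positive gain. Perform every such switch whose label is smaller than the labels of all the others that share a vertex with it. The switches performed are vertex-disjoint, so they give a 2-matching and their gains add. Each switch of positive gain is performed with probability at least some $c=c(\Delta,r)>0$. By Claim \ref{claim:switch}, the 2-matching $H_j$ obtained after $j$ rounds satisfies
\[
0\leq\mu_\la(G)-\mathbb E\,\val(H_j)\leq\big((1-c)^j+C\la/r\big)n .
\]
The quantity $\mathbb E\,g(d_{H_j}(v))$ depends only on a ball around $v$ whose radius depends on $r$ and $j$. Hence, for every $\e>0$, the ratio $\mu_\la(G)/n$ is within $\e$ of the average over the vertices of a bounded function of a ball of bounded radius. This function depends only on $\la$, $\Delta$ and $\e$.

For a general graph, delete all edges at vertices of degree greater than $\Delta$. A 2-matching has at most two edges at each such vertex, so $\mu_\la$ changes by $O(\la)$ for each of them. By local convergence their proportion is small w.h.p.\ when $\Delta$ is large. Balls in the new graph are determined by balls of radius one greater in the old graph. So for every $\e>0$, w.h.p.\ $\mu_\la(G_n)/n$ is within $\e$ of a constant determined by $\la$, $\e$ and the law of the limit. The lemma follows. \qed

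\section{Proof of Lemma \ref{lem:split}}\label{app:split}
If two of the sets are adjacent, put them in different classes. Then no separator exists. So assume that no two are adjacent. Let $\mathcal P$ be the family of paths which join two different sets and have no interior vertex in $Z$. Consider non-negative weights on $\mathcal P$ such that each vertex outside $Z$ carries total weight at most $1$, and let $\nu$ be the largest possible total weight. By linear programming duality there are $x_v\geq0$, with $x_v=0$ on $Z$ and $\sum_vx_v=\nu$, such that every path in $\mathcal P$ has $x$-weight at least $1$.

We show that $\nu\geq\sigma/2$, the bound of Garg, Vazirani and Yannakakis \cite{GVY}. Let $f(v)$ be the least $x$-weight of a path from $Z$ to $v$, including both ends. Choose $\rho$ uniformly from $[0,1/2)$ and put
\[
X=\{v:f(v)-x_v\leq\rho<f(v)\}.
\]
Then $X\cap Z=\emptyset$ and $\mathbb E|X|\leq2\nu$.

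Suppose that some $P\in\mathcal P$ avoids $X$. For adjacent $u,v$ we have $f(v)-x_v\leq f(u)$. By induction along $P$, all its vertices have $f\leq\rho$. Label each vertex of $P$ by a set $Z_j$ from which its value of $f$ is attained, giving the ends their own sets. Some two consecutive vertices have different labels. This yields a walk between two different sets of $x$-weight at most $2\rho<1$, which is impossible. So $X$ leaves the sets in distinct components, and $2\nu\geq\sigma$.

Now assign the sets to two classes independently at random. For some outcome, the paths joining different classes have total weight at least $\nu/2\geq\sigma/4$. Both classes are then non-empty. A separator meets each of these paths, and each of its vertices carries weight at most $1$. \qed

\section{Proof of Corollary \ref{cor:models}}\label{app:models}
In each case $G_n$ converges locally to a branching process tree. This is immediate in (a); see \cite{BR} for (b) and \cite{vdH} for (c). It remains to check stability.

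\paragraph{Part (a).} We use the sprinkling argument of \cite{ABS,KLS}. The survival probability $\theta(p)$ on the $d$-regular tree is continuous in $p$. Choose $p'<p$ with $\theta(p')\geq\theta(p)-\e$. Write $G_n=G'\cup G''$, where $G'$ and $G''$ are independent percolations on $H_n$ with parameters $p'$ and $p''>0$. For any fixed $k$, w.h.p.\ at least $(\theta(p)-2\e)n$ vertices lie in components of $G'$ with at least $k$ vertices. Partition these components into connected \emph{pieces} with between $k$ and $dk$ vertices.

Let $A$ and $B$ be disjoint unions of pieces, each with at least $\e n$ vertices. By Menger's theorem, $H_n$ has at least $h\e n$ edge-disjoint paths from $A$ to $B$. At least $h\e n/2$ of them have length at most $d/(h\e)$. By Chernoff's bound there is $\gamma>0$, independent of $k$, such that $G''$ contains at least $\gamma n$ of these paths with probability at least $1-e^{-\gamma n}$. There are at most $3^{n/k}$ pairs $(A,B)$. So if $k>2/\gamma$, then w.h.p.\ this holds for all of them.

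Let $|X|\leq\delta n$, where $\delta<\min\{\gamma/d,\e/(dk)\}$. The pieces avoiding $X$ cover at least $(\theta(p)-3\e)n$ vertices. The set $X$ meets fewer than $\gamma n$ members of any family of edge-disjoint paths. So these pieces cannot be divided into two groups, each with at least $\e n$ vertices, that are separated by $X$. Hence one component of $G_n-X$ contains all but at most $3\e n$ of their vertices.

\paragraph{Part (b).} Bollob\'as and Riordan \cite{BR} proved that for every $\e>0$ there is $\eta>0$ with the following property. Suppose that a degree sequence of large length $n$, with $n_j$ terms equal to $j$, satisfies $\sum_jj|n_j/n-\Pr(\mathcal D=j)|<\eta$. Then a uniform graph with these degrees has a component with at least $(\theta-\e)n$ vertices with probability at least $1-e^{-\eta n}$.

Fix $X$ with $|X|\leq\delta n$ and condition on the edges meeting $X$. Then $G_n-X$ is uniform given its degree sequence. The degrees of $G_n$ are uniformly integrable, so for small $\delta$ this sequence satisfies the condition above. For small $\delta$ there are also at most $e^{\eta n/2}$ choices of $X$. A union bound gives stability.

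\paragraph{Part (c).} Bollob\'as, Janson and Riordan \cite[Theorem 3.9]{BJR} proved that for every $\e>0$ there is $\delta>0$ such that, w.h.p., deleting any $\delta n$ vertices leaves a component with at least $(\theta-\e)n$ vertices. This is stability. \qed

\end{document}
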